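# Strichartz estimates and the Jacobi equation: a criterion for lossless estimates in the presence of trapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant, the non-endpoint Strichartz constant of an arbitrary manifold of bounded geometry on logarithmically long semiclassical time intervals. It is the Strichartz constant of the harmonic oscillators that quantize the Jacobi equation. On asymptotically conic manifolds with a logarithmic resolvent bound, this gives a necessary and sufficient condition for global lossless Strichartz estimates. One dominating unstable direction suffices, with no assumption on curvature or conjugate points. In particular, normally hyperbolic trapping causes no loss. We also show that the non-endpoint estimates of Burq, Gérard and Tzvetkov can be improved on every closed manifold.

## 1. Introduction

Let $(M,g)$ be a complete Riemannian manifold of dimension $n\ge2$, with Laplacian $\Delta\le0$. Fix a non-endpoint admissible pair:
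$$\frac2q+\frac nr=\frac n2,\qquad 2<q<\infty .$$
The lossless Strichartz estimate on a time interval $I$ is
$$\|e^{it\Delta}f\|_{L^q(I;L^r(M))}\le C\|f\|_{L^2(M)}.\tag{1.1}$$
Hassell and Zhang [HZ] proved (1.1) with $I=\mathbb R$, and its endpoint version, on nontrapping asymptotically conic manifolds with $n\ge3$. Nontrapping is not necessary. The main question, posed in [BGH], is which geometries force a loss, and how large that loss must be.

### Previous results

* On closed manifolds, (1.1) holds at frequency $\lambda$ for times $\lambda^{-1}$. This gives a loss of $\lambda^{1/q}$ on $[0,1]$ (Burq–Gérard–Tzvetkov [BGT]).
* On asymptotically conic manifolds, (1.1) holds on $[0,1]$ if the trapped set lies in a convex, negatively curved region and satisfies the pressure condition $P(1/2)<0$ (Burq–Guillarmou–Hassell [BGH]). Bouclet–Mizutani [BM] and Zhang–Zheng [ZZ] made this global in time.
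* In nonpositive curvature, (1.1) holds at frequency $\lambda$ for times $\lambda^{-1}\log\lambda$ [BHS, HS, HSTZ]. See [HQ] for inhomogeneous estimates.
* Huang–Sogge–Tao–Zhang [HSTZ] removed the pressure condition on negatively curved asymptotically hyperbolic surfaces. Z. Zhang [Z] transferred this to conic ends.

All these improvements on [BGT] assume a sign of the curvature near the trapped set. For spectral projections, C. Zhang [CZ] recently obtained sharp logarithmic gains on products and on manifolds without conjugate points.

### New results

Let $\gamma$ be a unit-speed geodesic, with a parallel orthonormal frame whose first vector is $\dot\gamma$. In this frame the Jacobi equation is $J''+R_\gamma(t)J=0$. The *Jacobi oscillator* of $\gamma$ is
$$i\partial_tw=-\tfrac12\Delta_zw+\tfrac12\langle R_\gamma(t)z,z\rangle w,\qquad z\in\mathbb R^n.\tag{1.2}$$
For an open set $\Omega\subset M$ put
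$$\mathcal K(T,\Omega)=\sup_\gamma\ \sup_{\|w(0)\|_2=1}\Big(\int_0^T1_\Omega(\gamma(t))\,\|w(t)\|_{L^r(\mathbb R^n)}^q\,dt\Big)^{1/q}.$$
This quantity depends only on the geodesics and their Jacobi fields.

For $\beta\in C_c^\infty((0,\infty))$ write $\beta_h=\beta(h\sqrt{-\Delta})$ and $U(t)=e^{ith\Delta/2}$. Put
$$\mathcal S_h(T,\Omega)=h^{1/q}\,\|U(t)\beta_h\|_{L^2(M)\to L^q([0,T];L^r(\Omega))}.$$
Up to a factor $2^{1/q}$, this is the Strichartz constant of $e^{it\Delta}\beta_h$ on $[0,hT/2]\times\Omega$.

**Theorem 1.** *Let $M$ have bounded geometry, and let $\Omega\Subset\Omega'\Subset M$ be nonempty open sets. There is $C$ such that for all $T\ge1$,*
$$\sup_{0<h\le e^{-T}}\mathcal S_h(T,\Omega)\le C\,\mathcal K(T,\Omega').$$
*Conversely, if $\beta=1$ near $1$, then $\mathcal K(T,\Omega)\le\liminf_{h\to0}\mathcal S_h(T,\Omega)$.*

There is no curvature or dynamical hypothesis. For closed $M$ we may take $\Omega=\Omega'=M$, and the two bounds match.

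Let $\mathsf P_\gamma(t,s)$ be the map $(J(s),J'(s))\mapsto(J(t),J'(t))$ on normal Jacobi fields.

**Theorem 2.** *Suppose the curvature is bounded. There are $c,C>0$ such that for every $\gamma$, every interval $I$, and every solution of (1.2) with $\|w\|_2=1$,*
$$\int_I\|w(t)\|_r^q\,dt\le C+C\sup_{s\in I}\int_I\langle t-s\rangle^{-1/n}\,\|\mathsf P_\gamma(t,s)\|^{-c}\,dt.\tag{1.3}$$
*If $\gamma|_I$ has no conjugate points, the left side is at most $C$.*

As in [BM], we call $M$ *asymptotically conic* if, outside a compact set, it is $(s_0,\infty)\times Y$ with $Y$ closed and $g=ds^2+s^2g_Y(s)$. Here $\partial_s^j(g_Y(s)-g_Y(\infty))=O(s^{-\nu-j})$ in every $C^k$ norm, for some $\nu>0$. This includes the scattering metrics of [HZ]. We consider the hypothesis
$$\|\chi(-\Delta-\lambda^2\mp i0)^{-1}\chi\|_{L^2\to L^2}\le C_\chi\frac{\log(2+\lambda)}{\lambda},\qquad\lambda\ge1,\ \chi\in C_c^\infty(M).\tag{R}$$
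This is the best bound compatible with trapping [BBR].

**Theorem 3.** *Let $M$ be asymptotically conic and satisfy (R). If $n\ge3$, the following are equivalent.*

*(a) Estimate (1.1) holds with $I=\mathbb R$.*

*(b) Estimate (1.1) holds with $I=[0,1]$.*

*(c) $\sup_T\mathcal K(T,\Omega)<\infty$ for every open $\Omega\Subset M$.*

*If $n=2$, then (b) and (c) are equivalent. The implication (b)$\Rightarrow$(c) does not need (R).*

Let $\varphi_t$ be the geodesic flow. A compact invariant set $K\subset SM$ has a *dominating unstable bundle* if there are $t_1>0$ and a continuous invariant splitting $T_K(SM)=E^u\oplus E'$, with $E^u\ne0$, such that
$$|d\varphi_{t_1}v|\ge4\max(1,|d\varphi_{t_1}v'|)$$
for all unit vectors $v\in E^u$, $v'\in E'$ at the same point. Hyperbolic sets have one. So do normally hyperbolic manifolds in the usual sense, where the normal rates dominate the tangential ones.

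**Corollary 4.** *Let $M$ be asymptotically conic and satisfy (R), and suppose its trapped set has a dominating unstable bundle. Then (1.1) holds with $I=\mathbb R$ if $n\ge3$, and with $I=[0,1]$ if $n=2$.*

For scattering metrics, (R) is known in the following two cases, so the conclusion is unconditional there.

1. *The trapped set is a normally hyperbolic smooth symplectic submanifold of $T^*M\setminus0$.* Here (R) follows from [WZ, NZ2] and the gluing theorem of [DV]. This is the type of trapping found at photon spheres. An example is $ds^2+(1+s^2)d\omega^2$ on $\mathbb R\times S^{n-1}$. For $n\ge3$, each of its trapped geodesics has infinitely many conjugate points.
2. *The trapped set is hyperbolic and $P(1/2)<0$* [NZ1, D]. Thus the curvature assumption of [BGH] can be dropped.

**Corollary 5.** *On every closed manifold, for $\lambda\ge2$,*
$$\|e^{it\Delta}\beta(\sqrt{-\Delta}/\lambda)f\|_{L^q([0,1];L^r)}\le C\lambda^{1/q}(\log\lambda)^{-1/(nq)}\|f\|_2 .$$
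*If $M$ has no conjugate points, or if $SM$ has a dominating unstable bundle, then (1.1) holds at frequency $\lambda$ on $[0,\lambda^{-1}\log\lambda]$.*

We make no claim at the endpoint $q=2$, where Theorem 1 is false (Remark 6.2). We do not know whether (R) alone implies (c).

**Method.** We split the data into a few large wave packets and a diffuse remainder. Outside a very small set of times, the remainder is small, and the large packets form disjoint clusters that follow Jacobi oscillators. The key step is Proposition 4.2: on any manifold, the lossless estimate holds on every sufficiently small set of times. Its proof uses dispersion along the geodesic, which focusing cannot undo. The use of bilinear estimates on logarithmic time scales is inspired by [BS, BHS].

## 2. Preliminaries

In Sections 2–5, $M$ has bounded geometry and $h$ is small. For upper bounds we assume $|\beta|\le1$. Put $\sigma(p)=\frac n2(\frac12-\frac1p)$, so that $\sigma(r)=1/q$. Fix a compact interval $\mathcal V\subset(0,\infty)$ whose interior contains $\operatorname{supp}\beta$. Fix $\tilde\beta\in C_c^\infty((0,\infty);[0,1])$ equal to $1$ near $\mathcal V$.

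We identify $T^*M$ with $TM$, and also write $d$ for the Sasaki distance. We localize only at points $\rho=(x,\xi)$ with $|\xi|$ below a large fixed constant. On that region $\varphi_t$ has Lipschitz constant at most $Ce^{C|t|}$.

We work with $|t|\le c_0\log(1/h)$, and **$c_0$ is always chosen last**. Each of the finitely many factors $e^{C|t|}$ that occur is then at most an arbitrarily small fixed power of $1/h$. *Negligible* means $O(h^N)$ with $N$ as large as we please, and $c_0$ may depend on $N$.

### Standard facts

**Finite speed.** If $d(X,Y)=D\ge C|t|+h^{1/2}$, then
$$\|1_XU(t)\beta_h1_Y\|_{L^2\to L^2\cap L^\infty}\le C_N(h/D)^N.\tag{2.1}$$
To see this, write $U(t)\beta_h$ as a superposition of the operators $\cos(s\sqrt{-\Delta})$. The weight is $O(h^{-1}(h/|s|)^N)$ for $|s|\ge C|t|/2$, with similar bounds on derivatives. Then use finite propagation speed and Sobolev embedding.

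**Short times** [BGT, §2]. The operator $\beta_h$ is a semiclassical pseudodifferential operator microsupported where $|\xi|\in\operatorname{supp}\beta$. Take a small chart, and extend the metric to $\mathbb R^n$ so that it is close to the Euclidean one. Let $\chi$ be a cutoff in the chart. For bounded $\xi$ and $|t|\le2t_0$, with $t_0$ small,
$$U(t)(\chi e^{ix\cdot\xi/h})=e^{i\Phi(t,x,\xi)/h}b(t,x,\xi;h)+O(h^\infty)\tag{2.2}$$
in every Sobolev norm. The amplitude $b$ is bounded in $C^\infty$ and supported in the chart, and $\Phi=x\cdot\xi-\frac t2g^{jk}(x)\xi_j\xi_k+t^2O_{C^\infty}(1)$. Moreover,
$$h^{\sigma(p)}\|U(t)\beta_hf\|_{L^{1/\sigma(p)}([0,t_0];L^p(\Omega))}\le C_p\|f\|_2\qquad\text{if }0\le\sigma(p)<\tfrac12.\tag{2.3}$$

**Lee's bilinear theorem** [L, Theorem 1.1]. Put $p_1=2(n+3)/(n+1)$, and let
$$T_jF(t,y)=\int_{\mathbb R^n}e^{i\lambda\Psi(t,y,\xi)}a_j(t,y,\xi)F(\xi)\,d\xi,\qquad j=1,2.$$
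Suppose the $a_j$ are supported in a fixed compact set, with $\xi$-supports at distance at least $1/2$. Suppose $\xi\mapsto(\partial_y\Psi,\partial_t\Psi)$ is sufficiently $C^2$-close to $\xi\mapsto(\xi,-|\xi|^2/2)$ for each $(t,y)$. Then for $\lambda\ge1$ and $\epsilon>0$,
$$\iint|T_1F_1\,T_2F_2|^{p_1/2}\,dy\,dt\le C_\epsilon\lambda^{-(n+1)+\epsilon}(\|F_1\|_2\|F_2\|_2)^{p_1/2}.\tag{2.4}$$
The constant is uniform when $\Psi$ and $a_j$ range over bounded subsets of $C^\infty$. This is the form used in [L, §3] and [BS, §3].

### Wave packets

Fix $\varrho_0>0$ so small that normal and Fermi coordinates are uniformly smooth on balls of radius $10\varrho_0$. For $\rho=(x,\xi)$ and $\psi$ supported in $B(x,2\varrho_0)$, define in a chart
$$\|\psi\|_{\rho,m}=\sum_{|j|+|k|\le m}\Big\|\Big(\frac{y-x}{h^{1/2}}\Big)^j\Big(\frac{hD_y-\xi}{h^{1/2}}\Big)^k\psi\Big\|_2 .$$
A change of chart replaces the operators in brackets by combinations of them with smooth bounded coefficients. So it gives an equivalent norm. Changing $\rho$ adds scalars to these operators. With $D=1+h^{-1/2}d(\rho,\rho')$, it follows that
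$$\|\psi\|_{\rho',m}\lesssim D^m\|\psi\|_{\rho,m},\qquad|\langle\psi,\psi'\rangle|\lesssim D^{-m}\|\psi\|_{\rho,m}\|\psi'\|_{\rho',m},\tag{2.5}$$
whenever the norms are defined.

Take a maximal $h^{1/2}$-separated set $\{x_i\}\subset M$. Choose $\chi_i\in C_c^\infty(B(x_i,2h^{1/2}))$ with $\sum\chi_i^2=1$ and $|\nabla^k\chi_i|\lesssim h^{-k/2}$. In normal coordinates $y$ at $x_i$, set
$$\phi_\alpha=(2\pi h^{1/2})^{-n/2}(\det g)^{-1/4}\chi_i\,e^{i\xi\cdot y/h},\qquad\alpha=(i,\xi),\quad\xi\in h^{1/2}\mathbb Z^n.$$
Write $\rho_\alpha=(x_\alpha,\xi_\alpha)=(x_i,\xi)$, and let $\gamma_\alpha(t)$ be the base point of $\varphi_t\rho_\alpha$. Parseval's identity for Fourier series gives
$$f=\sum\langle f,\phi_\alpha\rangle\phi_\alpha,\qquad\sum|\langle f,\phi_\alpha\rangle|^2=\|f\|_2^2,\qquad\Big\|\sum c_\alpha\phi_\alpha\Big\|_2\le\|c\|_{\ell^2}.$$
If $|\xi_\alpha|\in\mathcal V$, then $\|\phi_\alpha\|_{\rho_\alpha,m}\le C_m$. The pseudodifferential calculus gives
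$$\|\beta_h\phi_\alpha\|_2\lesssim(h/\langle\xi_\alpha\rangle)^N\ \text{ if }|\xi_\alpha|\notin\mathcal V,\qquad\|(1-\tilde\beta_h)\phi_\alpha\|_{H^N}\lesssim h^N\ \text{ if }|\xi_\alpha|\in\mathcal V.\tag{2.6}$$

The next lemma is the usual Gaussian beam construction; compare [CR].

**Lemma 2.1.** *Let $\rho=(x,\xi)$ with $v=|\xi|\in\mathcal V$. Let $\gamma$ be the geodesic with $\dot\gamma(0)=\xi/v$, and let $\psi\in C_c^\infty(B(x,\varrho_0))$.*

*(a) For each $N$ there are $m,C$ such that $U(t)\psi=\psi_t+e_t$ with*
$$\|\psi_t\|_{\varphi_t\rho,N}+h^{-N}\|e_t\|_{L^2\cap L^\infty}\le Ce^{C|t|}\|\psi\|_{\rho,m}.$$

*(b) In Fermi coordinates along $\gamma$, write $\psi=h^{-n/4}e^{ivy_1/h}w(0,h^{-1/2}y)$. Let $w$ solve*
$$i\partial_tw=H(t)w,\qquad H(t)=-\tfrac12\Delta_z+\tfrac{v^2}2\langle R_\gamma(vt)z,z\rangle .$$
*There is $m_0=m_0(n)$ such that for $2\le p\le\infty$,*
$$\big|\,h^{\sigma(p)}\|U(t)\psi\|_{L^p(M)}-\|w(t)\|_p\big|\le Ch^{1/2}e^{C|t|}\|\psi\|_{\rho,m_0}.$$

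*Proof.* In Fermi coordinates $y=(y_1,y')$ we have $\Delta=g^{jk}\partial_j\partial_k+b^j\partial_j$, where
$$g^{11}=1+\langle R_\gamma(y_1)y',y'\rangle+O(|y'|^3),\qquad g^{jk}=\delta^{jk}+O(|y'|^2),\qquad b^j=O(|y'|).$$
Put $z=h^{-1/2}(y_1-vt,y')$ and
$$\mathcal J_tw=h^{-n/4}e^{i(vy_1-v^2t/2)/h}\chi_0(h^{1/2}z)\,w(z).$$
Here $\chi_0$ is a fixed cutoff, equal to $1$ on $B(\gamma(vt),\varrho_0)$ and supported in $B(\gamma(vt),2\varrho_0)$. Conjugating by the phase turns $i\partial_t+\frac h2\Delta$ into
$$i\partial_t+\frac{v^2}{2h}+\frac{vD_{z_1}}{h^{1/2}}-\frac1{2h}g^{jk}\Xi_j\Xi_k+\frac i2b^j\Xi_j,\qquad\Xi_j=v\delta_{j1}+h^{1/2}D_{z_j}.$$
Its Taylor expansion is $i\partial_t-H(t)-\sum_{k\ge1}h^{k/2}Q_k(t)$. Each $Q_k$ is a polynomial in $(z,D_z)$ with uniformly bounded coefficients.

Let $\|w\|_{\Sigma^m}=\sum_{|j|+|k|\le m}\|z^jD^kw\|_2$. The propagator of $H(t)$ conjugates $(z,D_z)$ by a linear map of norm at most $Ce^{C|t-s|}$. Its norm on $\Sigma^m$ is therefore at most $C_me^{C_m|t-s|}$. Put $w_0=w$, and for $k\geq1$ solve
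$$(i\partial_t-H)w_k=\sum_{j=1}^kQ_jw_{k-j},\qquad w_k(0)=0.$$
Each $\Sigma^l$ norm of $w_k(t)$ is at most $Ce^{C|t|}\|\psi\|_{\rho,m}$, for some $m=m(k,l)$.

Set $\psi_t=\mathcal J_t\sum_{k<K}h^{k/2}w_k(t)$, so that $\psi_0=\psi$. Taylor's theorem gives
$$\|(1-h^2\Delta)^n(i\partial_t+\tfrac h2\Delta)\psi_t\|_2\le Ch^{K/2}e^{C|t|}\|\psi\|_{\rho,m(K)}.$$
Terms where $\chi_0$ is differentiated obey this bound because $|z|\gtrsim h^{-1/2}$ there. For large $K$, Duhamel's formula and Sobolev embedding give (a).

For (b), bound the terms $k\ge1$ by Sobolev embedding in $z$. For the term $k=0$, use that the volume density and the cutoff are both $1+O(h^{1/2}|z|)$. ∎

In particular, for each fixed $\delta>0$ and $|\xi_\alpha|\in\mathcal V$,
$$U(t)\phi_\alpha\text{ is negligible in }L^2\cap L^\infty\text{ outside }B(\gamma_\alpha(t),h^{1/2-\delta}).\tag{2.7}$$

The substitution $w(t,z)=v^{n/4}\tilde w(vt,v^{1/2}z)$ turns the equation in (b) into (1.2). It preserves the $L^2_z$ and $L^q_tL^r_z$ norms.

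## 3. A short-time inverse estimate

We use two measures of concentration:
$$\mathfrak c(f)=\sup\{|\langle f,\psi\rangle|:\|\psi\|_{\rho,2n+1}\le1\text{ for some }\rho\},$$
$$\mathfrak m_\kappa(f)=\sup_{0\le t\le t_0,\ x\in M}\|U(t)f\|_{L^2(B(x,h^{1/2+\kappa}))}.$$

**Proposition 3.1.** *Given $\delta,\kappa\in(0,1/10)$, there is $\delta'>0$ such that the following holds for small $h$. Let $\|f\|_2\le1$, with $f$ spectrally supported where $h\sqrt{-\Delta}\in\operatorname{supp}\tilde\beta$.*

*(a) If $\mathfrak c(f)\le h^\delta$, then $h^{1/q}\|U(t)f\|_{L^1([0,t_0];L^r(\Omega))}\le h^{\delta'}$.*

*(b) If $\mathfrak m_\kappa(f)\le h^\delta$, and $E\subset[0,t_0]$ has $|E|\le h^{5\kappa}$, then $h^{1/q}\|U(t)f\|_{L^q(E;L^r(\Omega))}\le h^{\delta'}$.*

*Proof.* Take a finite partition $\sum\chi^2=1$ near $\overline\Omega$, subordinate to small charts. By (2.1), (2.2) and the pseudodifferential calculus, $U(t)f$ equals on $\Omega$, up to $O(h^\infty)$, a finite sum of terms
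$$u(t,x)=(2\pi h)^{-n/2}\int_Qe^{i\Phi(t,x,\xi)/h}\,b\,F(\xi)\,d\xi,\qquad F=\mathcal F_h(\chi f).$$
Here $Q$ is a fixed cube and $\mathcal F_h$ is the unitary semiclassical Fourier transform. For a dyadic subcube $\omega\subset Q$, let $u_\omega$ be the same integral over $\omega$.

**Step 1: a pointwise decomposition.** This is a variant of the argument of Bourgain and Guth [BG]. We use dyadic side lengths $\theta\ge\theta_0$, where $\theta_0\in[h^{1/2},2h^{1/2})$. For cubes of side $\theta$, write $\omega\sim\omega'$ if their $\ell^\infty$ distance lies in $[\theta,4\theta]$. Put
$$G_\theta=\max_{\omega\sim\omega'}|u_\omega u_{\omega'}|^{1/2}\quad(\theta>\theta_0),\qquad G_{\theta_0}=\max_{\omega\text{ of side }\theta_0}|u_\omega|.$$

Fix $(t,x)$. Let $\mathcal G$ be a family of cubes of side $2\theta>2\theta_0$ lying in a $3\times\dots\times3$ block. Among their children, choose $\omega^*$ maximizing $|u_\omega(t,x)|$. Let $\mathcal G'$ consist of the children that equal or touch $\omega^*$. Every other child satisfies $\omega\sim\omega^*$ and $|u_\omega|\le|u_\omega u_{\omega^*}|^{1/2}$. Hence
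$$\Big|\sum_{\mathcal G}u_\omega\Big|\le\Big|\sum_{\mathcal G'}u_\omega\Big|+6^nG_\theta .$$
Iterating from $\mathcal G=\{Q\}$ gives
$$|u|\le6^n\sum_\theta G_\theta,\tag{3.1}$$
a sum of $O(\log(1/h))$ terms.

Put
$$\tau=h/\theta^2\le1,\qquad A=(\theta/h)^{n/2}=(h\tau)^{-n/4},\qquad\mu_\theta=A^{-1}\sup|u_\omega(t,x)|,$$
where the supremum is over $t\in[0,t_0]$, all $x$, and cubes of side $\theta$. Cauchy–Schwarz and the $L^2$ boundedness of the parametrix give
$$G_\theta\le A\mu_\theta\lesssim A,\qquad\|G_\theta(t)\|_2^2\le\sum_\omega\|u_\omega(t)\|_2^2\lesssim1.\tag{3.2}$$

**Step 2: the bilinear estimate.** We claim that for every $\epsilon>0$,
$$\int_0^{t_0}\!\!\int G_\theta^{p_1}\,dx\,dt\le C_\epsilon h^{-\epsilon}\tau A^{p_1-2}.\tag{3.3}$$
If $\tau\ge h^\epsilon$, which includes $\theta=\theta_0$, this follows from (3.2). Suppose $\tau<h^\epsilon$. Fix $\omega\sim\omega'$, and let $\xi_0$ be the centre of $\omega$.

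Use $y=\partial_\xi\Phi(t,x,\xi_0)$ as the space variable. Tile $y$-space by cubes $Y_k$ of side $\theta$ with centres $y_k$. Writing $y=y_k+\theta y'$ and $\xi=\xi_0+\theta\xi'$, we have
$$\Phi(t,x,\xi)=\Phi(t,x,\xi_0)+\theta y_k\cdot\xi'+\theta^2\Psi(t,y',\xi'),$$
$$\Psi=y'\cdot\xi'+\int_0^1(1-s)\langle\partial_\xi^2\Phi(t,x,\xi_0+s\theta\xi')\xi',\xi'\rangle\,ds.$$
For bounded $y',\xi'$, the phases $\Psi$ are bounded in $C^\infty$. Since $\partial_\xi^2\Phi=-tg^{-1}(x)+t^2O_{C^\infty}(1)$, they satisfy the hypotheses of (2.4) when the chart and $t_0$ are small.

Let $\chi_\omega$ be a bump function equal to $1$ on $\omega$ and supported in $\frac32\omega$. For a large constant $C_1$, put
$$F_{\omega,k}=\mathcal F_h1_{C_1Y_k}\mathcal F_h^{-1}(1_\omega F),\qquad\text{so that}\quad\sum_k\|F_{\omega,k}\|_2^2\lesssim\|1_\omega F\|_2^2.$$
On the tube $\{y\in Y_k\}$ we may replace $1_\omega F$ by $\chi_\omega F_{\omega,k}$, with error $O(h^\infty)$. Indeed, for $\tilde y\notin C_1Y_k$, each integration by parts in $\int e^{i(\Phi-\tilde y\cdot\xi)/h}b\chi_\omega\,d\xi$ gains a factor $\tau\theta/|\tilde y-y_k|$. The same holds for $\omega'$.

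Now (2.4), with $\lambda=1/\tau$, bounds the integral of $|u_\omega u_{\omega'}|^{p_1/2}$ over the tube by
$$C_\epsilon h^{-\epsilon}A^{p_1}\theta^n\tau^{n+1}(\|F_{\omega,k}\|_2\|F_{\omega',k}\|_2)^{p_1/2}+O(h^\infty).$$
We have $\theta^n\tau^{n}=A^{-2}$ and $p_1>2$. Summing over $k$ and over $\omega\sim\omega'$ proves (3.3).

Let $p_*=2(n+2)/n$. Then $p_*>p_1$ and $p_*\sigma(p_*)=1$. Since $A^{p-2}=(h\tau)^{-p\sigma(p)}$, estimates (3.2) and (3.3) give
$$h^{p\sigma(p)}\int_0^{t_0}\!\!\int G_\theta^p\lesssim h^{-\epsilon}\mu_\theta^{p-p_1}\tau^{1-p\sigma(p)}\quad(p\ge p_1),\qquad h\int_E\!\int G_\theta^{p_*}\lesssim\frac{|E|}\tau.\tag{3.4}$$

**Step 3: the size of $\mu_\theta$.** We claim that
$$\mu_\theta\lesssim h^{\kappa/4}+\begin{cases}\mathfrak m_\kappa(f),&\theta\ge h^{1/2-2\kappa},\\ h^{-(4n+2)\kappa}\,\mathfrak c(f),&\theta<h^{1/2-2\kappa}.\end{cases}\tag{3.5}$$
Fix $t$, $x$ and $\omega$. Choose $\zeta\in C_c^\infty(\omega;[0,1])$ equal to $1$ outside a subset of $\omega$ of measure $O(h^{\kappa/2}\theta^n)$, with $|\partial^k\zeta|\lesssim(h^{\kappa/2}\theta)^{-|k|}$. By Cauchy–Schwarz,
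$$|u_\omega(t,x)|\lesssim A\big(h^{\kappa/4}+|\langle f,\psi\rangle|\big),$$
where
$$\psi(y)=\frac{\chi(y)}{\sqrt{\det g(y)}}\,(h\theta)^{-n/2}\int e^{i(y\cdot\xi-\Phi(t,x,\xi))/h}\,\overline{b(t,x,\xi)}\,\zeta(\xi)\,d\xi,\qquad\|\psi\|_2\lesssim1.$$

Suppose $\theta\ge h^{1/2-2\kappa}$. By (2.2), $U(t)\psi(x')$ is an integral in $\xi$ with phase $\Phi(t,x',\xi)-\Phi(t,x,\xi)$. The gradient of this phase has size comparable to $|x'-x|$, and its higher derivatives are $O(|x'-x|)$. Outside $B(x,h^{1/2+\kappa})$, each integration by parts gains
$$\frac h{|x'-x|\,h^{\kappa/2}\theta}\lesssim h^{\kappa/2}.$$
Thus $|\langle f,\psi\rangle|=|\langle U(t)f,U(t)\psi\rangle|\lesssim\mathfrak m_\kappa(f)+O(h^\infty)$.

Suppose instead $\theta<h^{1/2-2\kappa}$. Let $\xi_0$ be the centre of $\omega$, and put $y_0=\partial_\xi\Phi(t,x,\xi_0)$. Each application of $h^{-1/2}(\xi-\xi_0)$ or $h^{1/2}\partial_\xi$ to $e^{-i(\Phi-y_0\cdot\xi)/h}\bar b\zeta$ costs $O(h^{-2\kappa})$. By Plancherel, $\|\psi\|_{(y_0,\xi_0),2n+1}\lesssim h^{-(4n+2)\kappa}$. This proves (3.5).

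**Step 4: conclusion.** Put $\nu_p(t)=h^{\sigma(p)}\|U(t)f\|_{L^p(\Omega)}$.

For (a), use (3.5) with $\kappa=\delta/(8n+4)$, and fix $p\in(p_1,p_*)$. For every $\theta$, either $\mu_\theta\lesssim h^{\kappa/4}$ or $\tau\le h^{4\kappa}$. Both exponents $p-p_1$ and $1-p\sigma(p)$ are positive. Taking $\epsilon$ small, (3.1) and (3.4) give $\|\nu_p\|_{L^1([0,t_0])}\le h^c$ for some $c>0$.

For (b), take $p=p_*$. If $\theta\ge h^{1/2-2\kappa}$, use (3.5) and the first bound in (3.4). Otherwise use the second bound and $|E|/\tau\le h^\kappa$. This gives $\|\nu_{p_*}\|_{L^{p_*}(E)}\le h^c$.

In either case, $\sigma(r)$ is an interior point of $[0,1/2]$. So we can write $\sigma(r)=\vartheta\sigma(p)+(1-\vartheta)\sigma(\tilde p)$ with $0<\vartheta<1$ and $0<\sigma(\tilde p)<1/2$. Then $\nu_r\le\nu_p^\vartheta\nu_{\tilde p}^{1-\vartheta}$. Hölder's inequality in $t$ and (2.3) finish the proof. ∎

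## 4. Small sets of times cause no loss

A wave confined to a ball much smaller than $h^{1/2}$ has a range of speeds much wider than $h^{1/2}$. It therefore cannot refocus into such a ball, even at a conjugate point.

**Lemma 4.1.** *Let $0<\kappa<1/10$ and $\varrho=h^{1/2+\kappa}$. For $x,y\in M$ and $t_0\le|t|\le c_0\log(1/h)$,*
$$\|1_{B(x,\varrho)}U(t)\beta_h1_{B(y,\varrho)}\|_{L^2\to L^2}\le h^{\kappa/4}.$$

*Proof.* Expand a function $f$ supported in $B(y,\varrho)$ in the packets $\phi_\alpha$. Only $O(1)$ base points $x_i$ occur, so fix one. By (2.6), (2.7), and (2.1) at time $0$, the packets contribute negligibly unless $\alpha$ lies in
$$\mathcal B=\{\alpha:\ x_\alpha=x_i,\ |\xi_\alpha|\in\mathcal V,\ d(\gamma_\alpha(t),x)\le h^{1/2-\kappa/8}\}.$$
It suffices to show that $\sum_{\mathcal B}|\langle f,\phi_\alpha\rangle|^2\lesssim h^{3\kappa/4}\|f\|_2^2$.

By the Lipschitz bound for $\varphi_t$, the cube of side $h^{1/2}$ centred at any $\xi_\alpha$ with $\alpha\in\mathcal B$ lies in
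$$\mathcal E=\{\xi\in T_{x_i}M:\ C^{-1}\le|\xi|\le C,\ d(\exp_{x_i}(t\xi),x)\le h^{1/2-\kappa/4}\}.$$
As $\xi$ moves along a ray from the origin, $\exp_{x_i}(t\xi)$ moves along a geodesic with speed $|t|$. Cut this geodesic into $O(|t|)$ minimizing arcs. Each arc meets $B(x,h^{1/2-\kappa/4})$ in length at most $2h^{1/2-\kappa/4}$. So every ray meets $\mathcal E$ in measure $O(h^{1/2-\kappa/4})$.

By polar coordinates, a ball of radius $h^{1/2-\kappa}$ therefore contains at most
$$Ch^{-n/2}\,h^{(n-1)(1/2-\kappa)}\,h^{1/2-\kappa/4}=Ch^{-n\kappa+3\kappa/4}\tag{4.1}$$
of the points $\xi_\alpha$, $\alpha\in\mathcal B$.

Let $\zeta$ be a bump function at scale $\varrho$, equal to $1$ on $B(y,\varrho)$. Then $\langle f,\phi_\alpha\rangle=\langle f,\zeta\phi_\alpha\rangle$. Integration by parts gives
$$|\langle\zeta\phi_\alpha,\zeta\phi_{\alpha'}\rangle|\lesssim h^{n\kappa}\big(1+|\xi_\alpha-\xi_{\alpha'}|/h^{1/2-\kappa}\big)^{-n-1}.$$
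By (4.1) and Schur's test, the Gram matrix of $(\zeta\phi_\alpha)_{\alpha\in\mathcal B}$ has norm $O(h^{3\kappa/4})$. This is the required bound. ∎

**Proposition 4.2.** *Let $0<\kappa<1/10$. There are $c_0,C>0$ such that for every measurable $E\subset[0,c_0\log(1/h)]$ with $|E|\le h^{5\kappa}$,*
$$h^{1/q}\|U(t)\beta_hf\|_{L^q(E;L^r(\Omega))}\le C\|f\|_2 .$$

*Proof.* Let $I_j=[jt_0,(j+1)t_0]$. Let $V_jf$ be the restriction of $h^{1/q}U(t)\beta_hf$ to $(E\cap I_j)\times\Omega$. By (2.3), the operators $V_j:L^2\to L^qL^r$ are uniformly bounded.

Let $\mathcal Z_j$ be the family of contractions $1_{B(x,\varrho)}U(t)\beta_h$, with $t\in I_j$ and $x\in M$. After a time translation, Proposition 3.1(b) says
$$\|f\|_2\le1\ \text{ and }\ \sup_{Z\in\mathcal Z_j}\|Zf\|_2\le h^\delta\quad\Longrightarrow\quad\|V_jf\|\le h^{\delta'}.\tag{4.2}$$

Let $|j-k|\ge2$ and $Z'\in\mathcal Z_k$. Lemma 4.1, applied to $|\beta|^2$, gives $\|ZZ'^*\|\le h^{\kappa/4}$ for all $Z\in\mathcal Z_j$. By (4.2), $\|V_jZ'^*\|\le h^{\delta_1}$ for some $\delta_1>0$. By duality, $\|Z'V_j^*\|\le h^{\delta_1}$ for all $Z'\in\mathcal Z_k$. Apply (4.2) again, now with index $k$, to get
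$$\|V_kV_j^*\|_{L^{q'}L^{r'}\to L^qL^r}\le Ch^{\delta_2},\qquad\delta_2>0.$$

In the operator matrix $(V_kV_j^*)$, the blocks with $|j-k|\le1$ form a bounded operator, because $\ell^{q'}\subset\ell^q$. The other $O(\log^2(1/h))$ blocks have total norm $o(1)$. The $TT^*$ argument finishes the proof. ∎

## 5. Proof of Theorem 1

**Lower bound.** Fix $\gamma$ and $w(0)\in C_c^\infty(\mathbb R^n)$ with $\|w(0)\|_2=1$. Let $\psi$ be the corresponding function in Lemma 2.1(b), with $v=1$. Then $\|\psi\|_2\to1$ and $\beta_h\psi=\psi+O(h^\infty)$. By Lemma 2.1,
$$h^{1/q}\|U(t)\psi\|_{L^r(\Omega)}\to\|w(t)\|_r\qquad\text{whenever }\gamma(t)\in\Omega .$$
Fatou's lemma and density give the lower bound.

**Upper bound.** Both $\mathcal S_h^q$ and $\mathcal K^q$ are increasing and subadditive in $T$, and $\mathcal K(1,\Omega')>0$. If $h$ is bounded below, then $T$ is bounded and Sobolev embedding suffices. So we may assume that $h$ is small and $1\le T\le c_0\log(1/h)$.

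Let $f=\beta_hf_0$ with $\|f_0\|_2\le1$. By (2.1), we may assume that $f_0$ is supported within distance $CT$ of $\Omega$. Put $c_\alpha=\langle f,\phi_\alpha\rangle$ and
$$\mathcal A=\{\alpha:|\xi_\alpha|\in\mathcal V,\ d(x_\alpha,\Omega)\le CT+1\},\qquad\#\mathcal A\le h^{-n}e^{C'T}.$$
By (2.1) and (2.6), $f-\sum_{\mathcal A}c_\alpha\phi_\alpha$ is negligible in $L^2$. Applying $\tilde\beta_h$ shows that it is negligible in every Sobolev norm.

Fix $\eta>0$ with $(12m_0+1)\eta\le1/4$. Call $\alpha\in\mathcal A$ *heavy* if $|c_\alpha|>h^\eta$, and *light* otherwise. There are at most $h^{-2\eta}$ heavy indices.

*The light part.* Let $f^\flat=\sum_{\rm light}c_\alpha\phi_\alpha$. Let $\|\psi\|_{\rho,2n+1}\le1$ and $0\le s\le T$. By Lemma 2.1(a), (2.5) and the Lipschitz bound for $\varphi_{-s}$, up to a negligible error,
$$|\langle U(s)f^\flat,\psi\rangle|\lesssim h^\eta e^{CT}\sum_{\alpha\in\mathcal A}\big(1+h^{-1/2}d(\rho_\alpha,\varphi_{-s}\rho)\big)^{-2n-1}.$$
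The terms at distance at most $1$ sum to $O(1)$. The others sum to at most $h^{n+1/2}\#\mathcal A\le1$. Hence $\mathfrak c(U(s)\tilde\beta_hf^\flat)\le h^{\eta/2}$, since $f^\flat-\tilde\beta_hf^\flat$ is negligible.

Proposition 3.1(a), applied on consecutive intervals, gives
$$\int_0^Th^{1/q}\|U(t)f^\flat\|_{L^r(\Omega)}\,dt\lesssim Th^{2\delta}$$
for some $\delta>0$ independent of $c_0$. So there is a set $E_1$ with $|E_1|\lesssim Th^\delta$ such that
$$h^{1/q}\|U(t)f^\flat\|_{L^r(\Omega)}\le h^\delta,\qquad t\in[0,T]\setminus E_1.\tag{5.1}$$

*Clusters.* Join two heavy indices if $d(\rho_\alpha,\rho_{\alpha'})\le h^{1/2-10\eta}$. Call the connected components $\Gamma$ of this graph clusters. Each has diameter at most $h^{1/2-12\eta}$. Put
$$f_\Gamma=\sum_{\alpha\in\Gamma}c_\alpha\phi_\alpha,\qquad a_\Gamma^2=\sum_{\alpha\in\Gamma}|c_\alpha|^2,\qquad\text{so that }\sum_\Gamma a_\Gamma^2\le1.$$
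Let $\rho_\Gamma$ be one of the points $\rho_\alpha$, $\alpha\in\Gamma$. Then $\|f_\Gamma\|_2\le a_\Gamma$. By (2.5) and Cauchy–Schwarz,
$$\|f_\Gamma\|_{\rho_\Gamma,m_0}\lesssim h^{-12m_0\eta-\eta}a_\Gamma\le h^{-1/4}a_\Gamma .$$
Lemma 2.1(b) now gives an oscillator solution $w_\Gamma$ with $\|w_\Gamma\|_2\le2a_\Gamma$ and
$$h^{1/q}\|U(t)f_\Gamma\|_{L^r(M)}\le\|w_\Gamma(t)\|_r+h^{1/8}a_\Gamma .$$
If the base point of $\varphi_t\rho_\Gamma$ is outside $\Omega'$, then $U(t)f_\Gamma$ is negligible on $\Omega$, by (2.7). Rescaling the speed to $1$ and using subadditivity, we obtain
$$h^{1/q}\|U(t)f_\Gamma\|_{L^q([0,T];L^r(\Omega))}\lesssim\mathcal K(T,\Omega')\,a_\Gamma.\tag{5.2}$$

*Collisions.* Let $\alpha$ and $\alpha'$ lie in different clusters. Then $d(\varphi_t\rho_\alpha,\varphi_t\rho_{\alpha'})\ge h^{1/2-9\eta}$ on $[0,T]$. Call $t$ a collision time for this pair if $d(\gamma_\alpha(t),\gamma_{\alpha'}(t))\le2h^{1/2-\eta}$.

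Suppose $t_1$ and $t_2$ are collision times with $0<|t_1-t_2|\le t_0$. For a geodesic of bounded speed,
$$\dot\gamma(t_1)=(t_2-t_1)^{-1}\exp_{\gamma(t_1)}^{-1}\gamma(t_2).$$
Applying this to both geodesics gives $h^{1/2-9\eta}\lesssim h^{1/2-\eta}/|t_1-t_2|$. Thus $|t_1-t_2|\lesssim h^{8\eta}$, and the collision times of one pair have measure $O(Th^{8\eta})$. There are at most $h^{-4\eta}$ pairs. So the set $E_2$ of all collision times satisfies $|E_2|\lesssim Th^{4\eta}$.

For $t\notin E_2$, the functions $U(t)f_\Gamma$ have disjoint supports up to negligible errors, by (2.7). Since $r\ge2$,
$$\Big\|\sum_\Gamma U(t)f_\Gamma\Big\|_{L^r(\Omega)}\le\Big(\sum_\Gamma\|U(t)f_\Gamma\|_{L^r(\Omega)}^2\Big)^{1/2}+O(h).$$

Let $E=E_1\cup E_2$. Since $q\ge2$, Minkowski's inequality together with (5.1) and (5.2) gives
$$h^{1/q}\|U(t)f\|_{L^q([0,T]\setminus E;L^r(\Omega))}\lesssim\mathcal K(T,\Omega').$$
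Finally, $|E|\le h^{5\kappa}$ with $\kappa=\min(\delta,\eta)/10$. Proposition 4.2 is uniform in $E$, so it bounds the norm over $E$ by a constant. ∎

## 6. The Jacobi oscillator

Let $W(t,s)$ be the propagator of (1.2), and write
$$\mathsf P_\gamma(t,s)=\begin{pmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{pmatrix},$$
with blocks of size $n-1$. The motion in $z_1$ is free. By the formula for metaplectic kernels [F, Chapter 4], the kernel of $W(t,s)$ has modulus $c_n(|t-s||\det\mathsf B|)^{-1/2}$ when $\det\mathsf B\ne0$. Interpolating with unitarity gives
$$\|W(t,s)\|_{L^{r'}\to L^r}\lesssim(|t-s|\,|\det\mathsf B|)^{-a},\qquad a=\frac12-\frac1r=\frac2{nq}.\tag{6.1}$$

We must integrate this bound across conjugate points. Determinant bounds that serve the same purpose as (6.3) and (6.5) below also appear in [CZ, §4].

Put $X(t,s)=\mathsf D\mathsf B^{-1}$. Since $\mathsf P_\gamma$ is symplectic, $X$ is symmetric and
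$$\mathsf C=X\mathsf A-\mathsf B^{-T},\qquad X(s,t)=-(\mathsf B^{-1}\mathsf A)^T .$$
Let $R_\perp$ be the normal block of $R_\gamma$. The Jacobi equation gives $\partial_t\mathsf B=\mathsf D$, $\partial_t\mathsf D=-R_\perp\mathsf B$, $\partial_s\mathsf B=-\mathsf A$ and $\partial_s\mathsf D=-\mathsf C$. Therefore
$$\partial_tX=-X^2-R_\perp(t),\qquad\partial_sX=\mathsf B^{-T}\mathsf B^{-1}.\tag{6.2}$$

**Lemma 6.1.** *Let $J,J'$ be intervals of length at most $1$. Let $E\subset J$ and $E'\subset J'$ be measurable, and let $\mu>0$.*

*(a) For each $s$, $\ |\{t\in J:\|X(t,s)\|>\mu\}|\le C/\mu$.*

*(b) $|\{(t,s)\in E\times E':\|\mathsf B(t,s)^{-1}\|>\mu\}|\le C(|E||E'|)^{1/2}/\mu$.*

*The constant depends only on $n$ and the curvature bound.*

*Proof.* By the Morse index theorem, a given point has at most $C$ conjugate points on any arc of length $1$. So, with one variable fixed, the bounded function $\Theta=\operatorname{tr}\arctan(X/\nu)$ is smooth off at most $C$ points of $J$ or $J'$. Thus the integrals of its derivatives over these intervals are $O(1)$, uniformly in $\nu>0$.

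By (6.2),
$$-\partial_t\Theta=\nu\operatorname{tr}\big[(\nu^2+X^2)^{-1}X^2\big]+O(1/\nu).$$
The first term is nonnegative, and it is at least $\nu/2$ where $\|X\|>\nu$. Taking $\nu=\mu$ proves (a) for $\mu\ge1$. The case $\mu<1$ is trivial.

Likewise,
$$\partial_s\Theta=\nu\operatorname{tr}\big[(\nu^2+X^2)^{-1}\mathsf B^{-T}\mathsf B^{-1}\big]\ge0,$$
and this is at least $\|\mathsf B^{-1}\|^2/(2\nu)$ where $\|X\|\le\nu$. For each $t$, the set of $s\in J'$ with $\|X\|\le\nu$ and $\|\mathsf B^{-1}\|>\mu$ therefore has measure at most $C\nu/\mu^2$. Together with (a), this bounds the measure in (b) by
$$C\big(|E'|/\nu+|E|\nu/\mu^2\big).$$
Take $\nu=\mu(|E'|/|E|)^{1/2}$. ∎

**Proof of Theorem 2.** Put $k(t,s)=|\det\mathsf B|^{-a}$ and $b=(n-1)a<2/q$. Then $k\le\|\mathsf B^{-1}\|^b$ and $b<1$. Integrating the distribution function in Lemma 6.1(b) gives
$$\iint_{E\times E'}k\lesssim(|E||E'|)^{1-b/2}.\tag{6.3}$$

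On $J\times J'$, the norm $\|\mathsf P_\gamma(t,s)\|$ is comparable to a constant $\mathsf N\ge1$. Take $\mu=\mathsf N^{1/(2n)}$. By Lemma 6.1, outside a set of measure $O(1/\mu)$ the matrices $\mathsf B^{-1}$, $\mathsf D\mathsf B^{-1}$ and $\mathsf B^{-1}\mathsf A$ all have norm at most $\mu$. At such points, the formula for $\mathsf C$ gives
$$\mathsf N\lesssim\mu^2\|\mathsf B\|\le\mu^n|\det\mathsf B|,$$
so $k\lesssim\mathsf N^{-a/2}$. By the weak $L^1$ bound in Lemma 6.1(b), the integral of $k$ over the exceptional set is $O(\mu^{b-1})$. Hence $\iint_{J\times J'}k\lesssim\mathsf N^{-c_1}$ for some $c_1>0$.

Fix $b'\in(b,2/q)$. A geometric mean of this bound and (6.3) gives
$$\iint_{E\times E'}k\lesssim\mathsf N^{-c_2}(|E||E'|)^{1-b'/2},\qquad c_2>0.$$
We have $q'(1-b'/2)>1$ and $|J|,|J'|\le1$. Integrating over level sets therefore gives
$$\iint_{J\times J'}k(t,s)|f_1(t)f_2(s)|\,dt\,ds\lesssim\mathsf N^{-c_2}\|f_1\|_{q'}\|f_2\|_{q'}.\tag{6.4}$$

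We may assume $I$ is bounded. Divide it into consecutive intervals $J_j$ of a small fixed length, the last possibly shorter. Let $m_{jl}$ be the norm of the operator with kernel $W(t,s)$ from $L^{q'}(J_l;L^{r'})$ to $L^q(J_j;L^r)$.

If $|j-l|\le1$, then $|\det\mathsf B|\gtrsim|t-s|^{n-1}$. By (6.1) and the Hardy–Littlewood–Sobolev inequality, $m_{jl}\lesssim1$. If $|j-l|\ge2$, then (6.1) and (6.4) give $m_{jl}\lesssim|j-l|^{-a}\mathsf N_{jl}^{-c_2}$.

The matrix $(m_{jl})$ is symmetric. The $TT^*$ argument and Young's inequality for kernels give
$$\int_I\|w\|_r^q\,dt\le\|(m_{jl})\|_{\ell^{q'}\to\ell^q}^{q/2}\le\sup_l\sum_jm_{jl}^{q/2}.$$
Since $aq/2=1/n$, this proves (1.3).

Now suppose $\gamma|_I$ has no conjugate points. Let $Y$ be the $n\times n$ Jacobi matrix with $Y=0$ and $Y'=\mathrm{Id}$ at the left endpoint of $I$. It is invertible in the interior of $I$. Reduction of order gives
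$$(t-s)\oplus\mathsf B(t,s)=Y(t)\Big(\int_s^t(Y^TY)^{-1}\Big)Y(s)^T.$$
Define $\vartheta$ by $\vartheta'=|\det Y|^{-2/n}$. Minkowski's determinant inequality yields
$$(|t-s||\det\mathsf B|)^{-a}\le\frac{\vartheta'(t)^{1/q}\,\vartheta'(s)^{1/q}}{|\vartheta(t)-\vartheta(s)|^{2/q}}.\tag{6.5}$$
The map $f\mapsto(f\,\vartheta'^{-1/q'})\circ\vartheta^{-1}$ preserves the $L^{q'}$ norm. So the Hardy–Littlewood–Sobolev inequality in the variable $\vartheta$ bounds this kernel from $L^{q'}$ to $L^q$, with a constant depending only on $q$. ∎

**Proof of Corollary 5.** Since $\|\mathsf P_\gamma\|\ge1$, estimate (1.3) gives
$$\mathcal K(T,M)\lesssim T^{(1-1/n)/q}.\tag{6.6}$$
Apply Theorem 1 with $h=1/\lambda$ and $T=\log\lambda$. Summing $q$-th powers over $O(\lambda/\log\lambda)$ time intervals gives the first assertion.

Under either extra hypothesis, $\mathcal K(T,M)$ is bounded by Theorem 2. In the second case we use that $\|\mathsf P_\gamma(t,s)\|$, which is the norm of $d\varphi_{t-s}$ on $T(SM)$, grows exponentially in $|t-s|$. ∎

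**Remark 6.2 (sharpness).** On the round sphere, let $w(0)$ be the ground state of the transverse oscillator times a normalized Gaussian of width $T^{1/2}$ in $z_1$. Then $\|w(t)\|_r\approx T^{-1/(nq)}$ on $[0,T]$, so (6.6) is sharp.

The proof of (6.6) also works at $q=2$, $n\ge3$, using [KT] for the blocks with $|j-l|\le1$. But normalized zonal harmonics of frequency $1/h$ have $L^{2n/(n-2)}$ norm comparable to $h^{-1/2}$. They give $\mathcal S_h(T,S^n)\gtrsim T^{1/2}$. So Theorem 1 fails at the endpoint.

## 7. Global estimates

Let $M$ be asymptotically conic. It has bounded geometry. Write $|x|$ for the radial variable, extended smoothly to $M$. We use three known results, with $R_0$ large and with $\beta_0\in C_c^\infty(\mathbb R)$ equal to $1$ on a large interval around $0$.

* **Low frequencies** [BM, Theorem 1.2]. If $n\ge3$, then (1.1) holds on $\mathbb R$ for $\beta_0(-\Delta)e^{it\Delta}f$.
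* **High frequencies near infinity** [BM, Theorem 1.3]. If $n\ge2$ and the cutoff resolvent is polynomially bounded, then (1.1) holds on $\mathbb R$ for $1_{|x|>R_0}(1-\beta_0(-\Delta))e^{it\Delta}f$.
* **The exterior resolvent** [CV]. With $\chi_\infty=1_{|x|>R_0}\langle x\rangle^{-1}$, we have $\|\chi_\infty(-\Delta-\lambda^2\mp i0)^{-1}\chi_\infty\|\le C/\lambda$ for large $\lambda$, whatever the trapping.

**Proof of Theorem 3.** Clearly (a) implies (b). If (b) holds, then $\mathcal S_h(T,\Omega)\le C$ whenever $hT\le2$. The lower bound in Theorem 1 then gives (c).

Assume (R). Put $\Omega=\{|x|<R_0+1\}$, $\Omega'=\{|x|<R_0+2\}$ and $L=\log(1/h)$. We first show that for small $h$, the function $u=U(t)\beta_hf$ satisfies
$$h^{1/q}\|u\|_{L^q(\mathbb R;L^r(\Omega))}\lesssim\mathcal K(L,\Omega')\|f\|_2.\tag{7.1}$$
We follow the gluing argument of [BGH].

By Stone's formula and Plancherel's theorem, (R) and the exterior resolvent bound give
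$$\|\langle x\rangle^{-1}u\|_{L^2(\mathbb R\times M)}\lesssim L^{1/2}\|f\|_2,\qquad\|\chi_\infty u\|_{L^2(\mathbb R\times M)}\lesssim\|f\|_2.\tag{7.2}$$
These hold for every $\beta\in C_c^\infty((0,\infty))$, and hence also for $h^2\Delta u$.

Take $\chi\in C_c^\infty(M)$ equal to $1$ on $\Omega'$. Take $\zeta\in C_c^\infty((-1,1))$ with $\sum_j\zeta(t-j)=1$. The function $u_j=\zeta(t/L-j)\chi u$ solves $(i\partial_t+\frac h2\Delta)u_j=F_j+G_j$, where
$$F_j=iL^{-1}\zeta'(t/L-j)\chi u,\qquad G_j=\tfrac h2\zeta(t/L-j)[\Delta,\chi]u .$$
The $G_j$ are supported in a fixed compact subset of $\{|x|>R_0\}$. By (7.2) and elliptic regularity,
$$\sum_j\big(L\|F_j\|_{L^2_{t,x}}^2+\|G_j\|_{L^2_{t,x}}^2\big)\lesssim\|f\|_2^2.\tag{7.3}$$

Duhamel's formula gives
$$\tilde\beta_h^2u_j(t)=-iU(t)\tilde\beta_h\int_{s<t}\tilde\beta_hU(-s)(F_j+G_j)(s)\,ds.$$
First drop the restriction $s<t$. By the dual of (7.2), the integral has $L^2$ norm at most $C(L^{1/2}\|F_j\|+\|G_j\|)$. Theorem 1 then applies on the interval $[(j-1)L,(j+1)L]$, which supports $u_j$. Since $q>2$, the Christ–Kiselev lemma [CK] restores the restriction. Thus
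$$h^{1/q}\|\tilde\beta_h^2u_j\|_{L^q(\mathbb R;L^r(\Omega))}\lesssim\mathcal K(L,\Omega')\big(L^{1/2}\|F_j\|+\|G_j\|\big).$$
The time supports have bounded overlap, and $\ell^2\subset\ell^q$. So (7.3) proves (7.1) with $\tilde\beta_h^2\chi u$ in place of $u$.

The difference is $u-\tilde\beta_h^2\chi u=\tilde\beta_h^2(1-\chi)u$. By (2.1), summed over dyadic shells, its $L^r(\Omega)$ norm is at most $Ch^N\|\langle x\rangle^{-1}u(t)\|_2$. This is negligible in $L^2_t\cap L^\infty_t$, by (7.2). So (7.1) holds.

Now assume (c). Then (7.1) is lossless:
$$\|e^{it\Delta}\beta_hf\|_{L^q(\mathbb R;L^r(\Omega))}\lesssim\|f\|_2.$$
Split $(1-\beta_0(-\Delta))e^{it\Delta}f$ into pieces $v_k$ with $\sqrt{-\Delta}\approx2^k$. The piece $v_k$ has time frequency of size $4^k$. The Littlewood–Paley inequality in $t$ for $L^r$-valued functions [B], followed by Minkowski's inequality, gives
$$\Big\|\sum_kv_k\Big\|_{L^qL^r(\Omega)}\lesssim\Big\|\Big(\sum_k|v_k|^2\Big)^{1/2}\Big\|_{L^qL^r(\Omega)}\le\Big(\sum_k\|v_k\|_{L^qL^r(\Omega)}^2\Big)^{1/2}\lesssim\|f\|_2 .$$
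With the two results of [BM], this proves (a) for $n\ge3$. For $n=2$, Sobolev embedding handles the low frequencies on $[0,1]$, which proves (b). ∎

By (6.6) and (7.1), hypothesis (R) alone limits the global loss at frequency $\lambda$ to $(\log\lambda)^{(1-1/n)/q}$.

**Proof of Corollary 4.** It suffices to verify (c) for $\Omega=\{|x|<R_1\}$ with $R_1$ large. The function $|x|^2$ is strictly convex near infinity. So the times at which a geodesic $\gamma$ lies in $\Omega$ form an interval $I$.

Extend the splitting $E^u\oplus E'$ continuously off the trapped set $K$. On a small neighbourhood $\mathcal U$ of $K$, the map $d\varphi_{t_1}$ preserves a narrow cone field around $E^u$ and expands its vectors by a factor of at least $2$.

By compactness, there is $T_1$ such that any unit vector whose geodesic stays in $\overline\Omega$ for $|t|\le T_1$ lies in $\mathcal U$. Hence $\dot\gamma(t)\in\mathcal U$ for all $t\in I$ at distance more than $T_1$ from the endpoints of $I$. A symplectic matrix and its inverse have the same norm, so
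$$\|\mathsf P_\gamma(t,s)\|\ge c\,e^{c|t-s|},\qquad s,t\in I,$$
uniformly in $\gamma$. Theorem 2 now gives (c), and Theorem 3 applies. ∎

## References

[B] J. Bourgain, *Vector-valued singular integrals and the $H^1$–BMO duality*, in Probability Theory and Harmonic Analysis, Dekker, 1986.

[BBR] J.-F. Bony, N. Burq, T. Ramond, *Minoration de la résolvante dans le cas captif*, C. R. Math. 348 (2010).

[BG] J. Bourgain, L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[BGH] N. Burq, C. Guillarmou, A. Hassell, *Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics*, Geom. Funct. Anal. 20 (2010).

[BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).

[BHS] M. Blair, X. Huang, C. Sogge, *Strichartz estimates for the Schrödinger equation on negatively curved compact manifolds*, arXiv:2304.05247.

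[BM] J.-M. Bouclet, H. Mizutani, *Global in time Strichartz inequalities on asymptotically flat manifolds with temperate trapping*, arXiv:1602.06287.

[BS] M. Blair, C. Sogge, *On Kakeya–Nikodym averages, $L^p$-norms and lower bounds for nodal sets of eigenfunctions in higher dimensions*, arXiv:1301.7468.

[CK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).

[CR] M. Combescure, D. Robert, *Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow*, Asymptot. Anal. 14 (1997).

[CV] F. Cardoso, G. Vodev, *Uniform estimates of the resolvent of the Laplace–Beltrami operator on infinite volume Riemannian manifolds II*, Ann. Henri Poincaré 3 (2002).

[CZ] C. Zhang, *Sharp logarithmic improvements for spectral projections*, arXiv:2612.01971.

[D] K. Datchev, *Local smoothing for scattering manifolds with hyperbolic trapped sets*, arXiv:0712.3237.

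[DV] K. Datchev, A. Vasy, *Gluing semiclassical resolvent estimates via propagation of singularities*, arXiv:1008.3964.

[F] G. Folland, *Harmonic Analysis in Phase Space*, Princeton University Press, 1989.

[HQ] X. Huang, C. Quinn, *Inhomogeneous Strichartz estimates on manifolds with nonpositive curvature and applications*, arXiv:2607.09085.

[HS] X. Huang, C. Sogge, *Strichartz estimates for the Schrödinger equation on compact manifolds with nonpositive sectional curvature*, 2024.

[HSTZ] X. Huang, C. Sogge, Z. Tao, Z. Zhang, *Lossless Strichartz and spectral projection estimates on unbounded manifolds*, arXiv:2504.07238.

[HZ] A. Hassell, J. Zhang, *Global-in-time Strichartz estimates on non-trapping asymptotically conic manifolds*, arXiv:1310.0909.

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[L] S. Lee, *Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces*, J. Funct. Anal. 241 (2006).

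[NZ1] S. Nonnenmacher, M. Zworski, *Quantum decay rates in chaotic scattering*, Acta Math. 203 (2009).

[NZ2] S. Nonnenmacher, M. Zworski, *Decay of correlations for normally hyperbolic trapping*, Invent. Math. 200 (2015).

[WZ] J. Wunsch, M. Zworski, *Resolvent estimates for normally hyperbolic trapped sets*, arXiv:1003.4640.

[Z] Z. Zhang, *Strichartz and spectral projection estimates on asymptotically conic manifolds*, arXiv:2605.07629.

[ZZ] J. Zhang, J. Zheng, *Global-in-time Strichartz estimates for Schrödinger on scattering manifolds*, arXiv:1702.05811.
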